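\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pn}{\mathbb{P}_n}
\newcommand{\fh}{\hat f_n}
\newcommand{\Gh}{\hat G_n}
\newcommand{\Ph}{\hat P_n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\op}{o_{\mathbb P}}
\newcommand{\Op}{O_{\mathbb P}}

\title{On the Limit Distribution and Efficiency of Maximum Likelihood Plug-in Estimators in Gaussian Mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kiefer--Wolfowitz nonparametric maximum likelihood estimator of a Gaussian location mixture, computed with no constraint on the mixing distribution. We determine the pointwise limit law of the fitted density, of all its derivatives, and of the resulting empirical Bayes posterior moments. Suppose that the true mixing distribution is compactly supported and not purely singular, and let $f$ be the mixture density. Then the error in the $r$th derivative at $x$, multiplied by $\sqrt n\,(\log\log n/\log n)^{(2r+1)/4}$, is asymptotically normal with mean zero and variance $f(x)/\{(2r+1)\pi\}$. The convergence is uniform over large classes of mixing distributions, and a matching lower bound shows that the plug-in estimators are locally asymptotically minimax, constant included. Earlier work on this estimator bounds global losses, such as the Hellinger distance and the regret, and leaves its pointwise distribution open.

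\medskip\noindent\textbf{Keywords:} efficient estimation, empirical Bayes, mixture model, nonparametric maximum likelihood estimator, orthogonal polynomials, Tweedie's formula.
\end{abstract}

\section{Introduction}
The Gaussian location mixture is the basic model of empirical Bayes analysis, and the nonparametric maximum likelihood estimator (NPMLE) of \citet{KW56} is a standard way to fit it; see \citet{L95}, \citet{KM14} and \citet{E19}. It requires no bandwidth, penalty or choice of the number of components. Once it has been computed, the marginal density and the posterior moments are estimated by substituting it for the unknown prior.

The accuracy of these estimators in global losses is well understood up to logarithmic factors. Their sampling distribution is not. It is a long-standing open problem to find the limit law of the fitted density, or of the fitted posterior mean, at a given point. The difficulty is that the likelihood is maximized on the boundary of an infinite dimensional convex set, at a discrete measure whose atoms are random in number and position. It is not clear in advance how much smoothing this amounts to, or whether the bias is smaller than the noise.

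In this paper we solve the problem for all compactly supported priors that are not too close to being finitely supported. These include every such prior with a nonzero absolutely continuous part. We also show that the plug-in estimators are efficient.

\subsection{Problem formulation and a summary of the results}
Let $\phi$ be the standard normal density, and write $f_\nu(x):=\int\phi(x-\theta)\,d\nu(\theta)$ for a finite measure $\nu$. We observe i.i.d.\ variables $X_1,\dots,X_n$ with density $f=f_G$, where the prior $G$ is unknown. The NPMLE $\Gh$ maximizes $\sum_i\log f_\nu(X_i)$ over \emph{all} probability measures $\nu$ on $\R$, and $\fh:=f_{\Gh}$. Put
\[
\lambda_n:=\frac{\log n}{\log\log n}.
\]
Theorem~\ref{thm:main} states that, for every $x\in\R$ and every integer $r\ge0$,
\begin{equation}\label{eq:intro}
\frac{\sqrt n}{\lambda_n^{(2r+1)/4}}\Big(\fh^{(r)}(x)-f^{(r)}(x)\Big)\stackrel{d}{\to}N\Big(0,\frac{f(x)}{(2r+1)\pi}\Big).
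\end{equation}
Theorem~\ref{thm:eff} shows that no estimator improves on the rate or on the variance, even if $G$ is known up to a density factor arbitrarily close to one. Corollary~\ref{cor:post} transfers both statements to posterior moments. For the posterior mean $\delta(x)=x+f'(x)/f(x)$ and its plug-in estimator $\hat\delta_n(x)$, it gives
\begin{equation}\label{eq:intro2}
\frac{\sqrt n}{\lambda_n^{3/4}}\big(\hat\delta_n(x)-\delta(x)\big)\stackrel{d}{\to}N\Big(0,\frac1{3\pi f(x)}\Big).
\end{equation}

Our starting point is an idea of \citet{MS18}, who proved efficiency of plug-in functionals of the Grenander estimator. They observed that the fitted and the empirical distributions integrate a large family of functions identically, so that the usual one-step bias correction vanishes (their Section~4). They also used the fact that a Hellinger rate suffices to remove the second order remainder. We follow the same plan, but must overcome two obstacles. Our functionals cannot be estimated at rate $\sqrt n$, so the influence function changes with $n$. Moreover, the likelihood equations remove the correction only in about $\lambda_n$ directions. The core of the proof shows that the passage from directions in which the NPMLE follows the data to directions in which it is constrained takes only $o(\sqrt{\lambda_n})$ dimensions. This is abrupt enough for the bias to disappear.

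\subsection{Comparison with the literature}
Nearly parametric Hellinger rates for $\fh$ were proved by \citet{GV01} and \citet{Z09}. Regret bounds for the plug-in posterior mean are due to \citet{JZ09}, with multivariate extensions by \citet{SG20} and \citet{SGS25}. \citet{PW20} bound the number of atoms of $\Gh$, and the quantity $\lambda_n$ appears in the regret lower bound of \citet{PW21} for compactly supported priors. None of these results gives a limit law.

The closest distributional results concern $\sqrt n$-estimable quantities. \citet{LT84} showed, under conditions on the prior, that the NPMLE of the probabilities of a Poisson mixture is asymptotically equivalent to the empirical frequencies. \citet{vdG97} gave conditions for asymptotic normality of differentiable linear functionals in mixture models. The value of a Gaussian mixture density at a point is not such a functional. For the likelihood ratio statistic over a bounded parameter set, \citet{ZV25} proved that there is a tight limit exactly when the true prior is finitely supported. Our priors lie on the other side of that dichotomy. \citet{IW22} construct confidence intervals for empirical Bayes estimands by methods that need no limit law for the NPMLE, and \citet{GL96} obtain sharp pointwise minimax results for analytic densities with kernel estimators. To our knowledge, \eqref{eq:intro} and \eqref{eq:intro2} are the first pointwise limit laws for the Gaussian mixture NPMLE under a prior with infinite support.

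Several of our tools are borrowed. Moment matching, Gauss quadrature and polynomial interpolation are standard for Gaussian mixtures; see \citet{GV01} and \citet{WY20}. Integration by parts for recurrence coefficients, and the comparison of Christoffel functions through polynomial multipliers, go back to Freud and Nevai; see \citet{N86}, and \citet{LL01} for general estimates of the type of Lemma~\ref{lem:op}. Measuring a one-parameter family by the length of a spherical curve is an idea of \citet{H39}.

\subsection{Organization of the paper}
Section~\ref{sec:main} contains the assumptions and the limit theorem. Section~\ref{sec:eff} treats efficiency and Section~\ref{sec:post} treats posterior moments. Section~\ref{sec:disc} describes the cases that remain open. All proofs are in Section~\ref{sec:proofs}.

\section{Estimation of the Density and Its Derivatives}\label{sec:main}

\subsection{Preliminaries}
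Let $P$ and $\Ph$ be the distributions with densities $f$ and $\fh$, and let $\Pn$ be the empirical measure. We write $P[g]$ for $\int g\,dP$ and $P[g;J]$ for $\int_Jg\,dP$. Throughout, $Z$ is a standard normal variable with distribution function $\Phi$. We use the following classical description of the NPMLE.

\begin{proposition}[\citealp{L83,L95}]
The NPMLE exists, is supported in $[\min_iX_i,\max_iX_i]$, and satisfies
\begin{equation}\label{eq:kkt}
\Pn\big[\phi(\cdot-\theta)/\fh\big]\le1\quad\text{for all }\theta\in\R,
\end{equation}
with equality on the support of $\Gh$.
\end{proposition}

\subsection{Assumptions}
For constants $A,c>0$, let $\mathcal G(A,c)$ be the class of priors $G$ with the following two properties.
\begin{itemize}
\item[(A1)] $G$ is supported in $[-A,A]$.
\item[(A2)] $\int p^2\,dG\ge c^m$ for every $m\ge1$ and every monic polynomial $p$ of degree $m$.
\end{itemize}
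The estimator uses neither constant. Condition (A2) keeps $G$ away from the finitely supported measures. It holds for some $c$ whenever $G\ge\varepsilon\nu$ for some $\varepsilon>0$ and some probability measure $\nu$ with $K:=\sup_{z\in\mathbb C}\int\log(1/|\theta-z|)\,d\nu(\theta)<\infty$, because Jensen's inequality then gives $\int p^2dG\ge\varepsilon e^{-2Km}$. Any $\nu$ with a bounded density qualifies, and so does the Cantor distribution. In particular $G$ may have atoms and gaps, as spike-and-slab priors do, and no smoothness is required.

\subsection{Asymptotic normality of $\fh^{(r)}(x)$}
Fix an integer $r\ge0$ and define
\[
s_n^2(G,x):=\frac{f_G(x)}{(2r+1)\pi}\,\frac{\lambda_n^{r+1/2}}{n}.
\]

\begin{theorem}\label{thm:main}
For all $A,c>0$, uniformly in $G\in\mathcal G(A,c)$, $|x|\le A$ and $y\in\R$,
\[
\mathbb P_G\bigg(\frac{\fh^{(r)}(x)-f_G^{(r)}(x)}{s_n(G,x)}\le y\bigg)-\Phi(y)\to0.
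\]
\end{theorem}
Since $A$ can be enlarged, this gives \eqref{eq:intro} for every $x$. The proof is in Section~\ref{sec:pfmain}.

\begin{remark}[Asymptotic linearity]
The proof shows that the error equals $(\Pn-P)[\psi\phi/f]+\op(s_n)$, where $\psi$ is a nonrandom polynomial of degree $(1+o(1))\lambda_n$. Thus $\lambda_n$ plays the role of the number of degrees of freedom of the fit.
\end{remark}

\begin{remark}[Connection to kernel estimators]
The sinc kernel estimator of $f^{(r)}(x)$ with frequency cutoff $b$ has asymptotic variance $f(x)b^{2r+1}/\{(2r+1)\pi n\}$. The usual cutoff for Gaussian mixtures is of order $\sqrt{\log n}$. The asymptotic variance of the NPMLE is smaller than the resulting one by a factor of order $(\log\log n)^{r+1/2}$.
\end{remark}

\section{Efficiency of the Plug-in Estimator}\label{sec:eff}
For $0<\varepsilon<1$, let $\mathcal N_\varepsilon(G)$ be the set of priors $G'\ll G$ with $|dG'/dG-1|\le\varepsilon$. Let $W\ge0$ be a bounded, continuous and even loss function that is nondecreasing on $[0,\infty)$. The next result is proved in Section~\ref{sec:pfeff}.

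\begin{theorem}\label{thm:eff}
Let $G$ satisfy (A1)--(A2), and fix $x\in\R$ and $\varepsilon\in(0,1)$. Every sequence of estimators $T_n$ satisfies
\[
\liminf_{n\to\infty}\ \sup_{G'\in\mathcal N_\varepsilon(G)}\E_{G'}W\bigg(\frac{T_n-f_{G'}^{(r)}(x)}{s_n(G',x)}\bigg)\ge\E W(Z).
\]
For $T_n=\fh^{(r)}(x)$ the supremum converges to $\E W(Z)$.
\end{theorem}

\begin{remark}[No cost of adaptation]
The competitors $T_n$ may depend on $G$ and $\varepsilon$, so they know the support of the prior exactly. The NPMLE matches the best of them without this information.
\end{remark}

\section{Plug-in Estimation of Posterior Moments}\label{sec:post}
For a polynomial $h$, let
\[
\delta_h(G,x):=\frac{1}{f_G(x)}\int h(\theta)\phi(x-\theta)\,dG(\theta)
\]
be the posterior expectation of $h(\theta)$ given $X=x$.

\begin{corollary}\label{cor:post}
Let $h$ be monic of degree $r\ge1$. Theorems~\ref{thm:main} and~\ref{thm:eff} remain true when $f_G^{(r)}(x)$, $\fh^{(r)}(x)$ and $s_n(G,x)$ are replaced by $\delta_h(G,x)$, $\delta_h(\Gh,x)$ and $s_n(G,x)/f_G(x)$.
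\end{corollary}

\begin{remark}[Confidence intervals]
The case $h(\theta)=\theta$ is \eqref{eq:intro2}. Since $\fh(x)$ is consistent, the interval
\[
\hat\delta_n(x)\pm\Phi^{-1}(1-\alpha/2)\,\frac{\lambda_n^{3/4}}{\{3\pi n\fh(x)\}^{1/2}}
\]
covers the posterior mean with probability tending to $1-\alpha$, uniformly over $\mathcal G(A,c)$. This is a first order statement. The relative errors in our proof decay very slowly, and we make no claim about coverage at moderate sample sizes.
\end{remark}

\section{Discussion}\label{sec:disc}
Under (A1)--(A2), maximum likelihood selects the asymptotically optimal amount of smoothing for every derivative and every point at once. Two kinds of priors are outside our results. For finitely supported priors we expect a parametric rate and a non-normal limit. For priors with Gaussian or heavier tails we expect a normal limit with a different normalization. Our linearization does not apply there, because it needs the effective dimension to be $o(\log n)$. It would also be useful to have a data-driven standard error that is accurate at moderate $n$, and to treat non-polynomial posterior functionals such as local false sign rates.

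\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}
It suffices to prove convergence in distribution when $G\in\mathcal G(A,c)$ and $x\in[-A,A]$ vary arbitrarily with $n$. Constants $C$ depend only on $A,c,r$ and may change from line to line. We take $n$ large. We first set up notation and state three lemmas, whose proofs are deferred, and then argue in four steps.

\paragraph{The effective degree.}
Let $p_i$ be the monic orthogonal polynomials of $G$, and let $\tau_i:=\int p_i^2dG\in[c^i,A^{2i}]$. Let $m$ be the largest integer with $\tau_m\ge\sqrt{(2m)!/n}$, and put $k:=2m$. Then
\begin{equation}\label{eq:k}
\tau_m\ge\sqrt{k!/n},\qquad\tau_{m+1}<\sqrt{(k+2)!/n}.
\end{equation}
Hence $k!=ne^{O(k)}$ and $k\sim\lambda_n$. In particular $e^{Ck}=n^{o(1)}$ and $\log n\le e^{\sqrt k}$.

The NPMLE is translation equivariant, and translation does not change $\tau_i$. So, after doubling $A$, we may assume that the zeros of $p_m$ sum to zero. By interlacing, the zeros of $p_{m+1}$ then sum to a number in $[-A,A]$. Expanding $\log(1-\theta/z)$ at each zero $\theta$ gives
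\begin{equation}\label{eq:center}
\big|\log|p_i(z)^2/z^{2i}|\big|\le C(1+k/|z|^2),\qquad i\in\{m,m+1\},\ |z|\ge2A.
\end{equation}
Set
\[
B:=k^{1/4},\qquad v:=2\lceil\sqrt{k/\log k}\,\rceil,\qquad k_\pm:=k\pm v.
\]
Bounds on random quantities are understood to hold with probability tending to one. We write $a\preceq b$ if $a\le e^{C\sqrt k}b$. A quantity is \emph{negligible} if, for every constant $K$, its absolute value is at most $n^{-1/2}e^{-K\sqrt k}$. Since $v\log B\ge\frac12\sqrt{k\log k}$, any nonnegative quantity $\preceq n^{-1/2}(C/B)^v$ is negligible.

\paragraph{The Hilbert space.}
Let $H_j$ be the Hermite polynomials, defined by
\[
e_\theta(t):=e^{\theta t-\theta^2/2}=\sum_{j\ge0}\theta^jH_j(t)/j!,
\]
and let $e_\nu:=\int e_\theta\,d\nu(\theta)=f_\nu/\phi$. Recall that $\int H_jf_\nu=\int\theta^jd\nu$. Put
\[
M:=e_G=f/\phi,\qquad w:=\phi/M,\qquad\Delta:=e_{\Gh-G}.
\]
Then $|M'/M|\le A$ and $|\log M(t)|\le A|t|+A^2/2$. Let $\ip\cdot\cdot$ and $\|\cdot\|$ refer to $L^2(w)$, and let $q_j$ be the orthonormal polynomials of $w$, with positive leading coefficients. Let $\Pi_j$ be the orthogonal projection onto the space $\mathcal P_j$ of polynomials of degree less than $j$. Write $\Pi_j^\perp:=I-\Pi_j$ and $\Pi_\pm:=\Pi_{k_\pm}$. We use three linear functionals:
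\[
\ell(u):=(\phi u)^{(r)}(x),\qquad\xi(u):=(\Pn-P)[u/M],\qquad\Lambda(u):=(\Pn-\Ph)[u\phi/\fh].
\]
The estimation error is $\ell(\Delta)$. For nonrandom $u$ we have $\E\xi(u)^2\le\|u\|^2/n$. Also $\ip u\Delta=(\Ph-P)[u/M]$. The functional $\Lambda$ is the one-step correction, and \eqref{eq:kkt} says that
\begin{equation}\label{eq:kkt2}
\Lambda(e_\theta)\le0\quad\text{for all }\theta\in\R,\text{ with equality on the support of }\Gh.
\end{equation}

The first two lemmas hold uniformly over $|x|\le A$ and over the weights $w$ arising from all priors on $[-A,A]$. These include $w=\phi$, for which $q_j=H_j/\sqrt{j!}$.

\begin{lemma}\label{lem:op}
\begin{itemize}
\item[(i)] In the recurrence $tq_j=a_{j+1}q_{j+1}+b_jq_j+a_jq_{j-1}$, we have $a_j\asymp\sqrt j$ and $|b_j|\le A$.
\item[(ii)] $\|e^{s|t|}p\|\le Ce^{C(s\sqrt j+s^2)}\|p\|$ for $p\in\mathcal P_j$ and $s\ge0$. In particular, the norms of $L^2(w)$ and $L^2(\phi)$ agree on $\mathcal P_j$ up to a factor $e^{C\sqrt j}$.
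\item[(iii)] $|q_i(t)|+|q_i'(t)|\le e^{Ck}(1+|t|/\sqrt k)^i$ for $i\le2k$.
\item[(iv)] For each $r\ge0$, $w(x)\sum_{i<j}q_i^{(r)}(x)^2\sim j^{r+1/2}/\{(2r+1)\pi\}$ as $j\to\infty$.
\item[(v)] For each $r\ge0$, $|q_j^{(r)}(x)|\le Cj^{r/2-1/4}$ for all $j\ge1$.
\end{itemize}
\end{lemma}

Let $\psi_j:=\sum_{i<j}\ell(q_i)q_i$, so that $\ell(\Pi_ju)=\ip{\psi_j}u$. Lemma~\ref{lem:op} and Leibniz's rule give
\begin{gather}
\|\psi_j\|^2\sim\frac{f(x)j^{r+1/2}}{(2r+1)\pi},\qquad|\ell(q_j)|\le Cj^{r/2-1/4},\label{eq:psi}\\
\|H_j\|+|\ell(H_j)|\le Ce^{C\sqrt j}\sqrt{j!}.\label{eq:herm}
\end{gather}

\begin{lemma}\label{lem:cone}
Fix $C_0\ge1$, on which the constants below may depend. For large even $j$, let $\mathcal C_j$ be the cone of functions $\Pi_j^\perp e_\nu$, where $\nu$ is a finite positive measure on $[-C_0\sqrt j,C_0\sqrt j]$. Then:
\begin{itemize}
\item[(i)] $\ip u{e_\theta}\ge0$ for all $u\in\mathcal C_j$ and $\theta\in\R$;
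\item[(ii)] $|\ell(u)|\le Cj^{r/2-1/4}\|u\|$ for all $u\in\mathcal C_j$;
\item[(iii)] $\E\sup\{\xi(u)^2:u\in\mathcal C_j,\ \|u\|\le1\}\le C\sqrt j/n$.
\end{itemize}
\end{lemma}

Call a function $u$ \emph{tame} if $|u(t)|+|u'(t)|\le\exp\{L(k+\sqrt k|t|)\}$ for all $t$, where $L$ is a sufficiently large constant. By Lemma~\ref{lem:op}(iii), polynomials of degree at most $2k$ and norm at most $e^k$ are tame.

\begin{lemma}\label{lem:lin}
There is a constant $C$ such that, for every fixed $L$, the following hold with probability tending to one:
\begin{itemize}
\item[(i)] $0\le-\Lambda(M)\le C(\log n)^2/n$;
\item[(ii)] $|\ip u\Delta|\le C\|u\|n^{-1/2}\log n+n^{-3/5}$ for all tame $u$;
\item[(iii)] $|\Lambda(u)-\xi(u)+\ip u\Delta|\le n^{-3/5}$ for all tame $u$.
\end{itemize}
\end{lemma}

\medskip\noindent\textbf{Step 1: the one-step correction is negligible below degree $k_-$.} We claim that
\begin{equation}\label{eq:free}
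\sup\{|\Lambda(u)|:u\in\mathcal P_{k_-},\ \|u\|\le1\}\quad\text{is negligible}.
\end{equation}
The entire function $D(z):=-\Lambda(e_z)=-\sum_jz^j\Lambda(H_j)/j!$ is nonnegative on $\R$ by \eqref{eq:kkt2}. By Lemma~\ref{lem:lin}(i), $\int D\,dG\preceq1/n$.

Using \eqref{eq:herm}, $\sqrt j\le\sqrt k+j/\sqrt k$ and $\sum_js^j/\sqrt{j!}\le Cse^{s^2/2}$ for $s\ge1$, we get
\[
\sum_j(\sqrt k+1)^j\|H_j\|/j!\preceq e^{k/2}.
\]
So, uniformly on the disc $|z|\le\sqrt k+1$, we have $\|e_z\|\preceq e^{k/2}$ and, by Markov's inequality, $|\xi(e_z)|\preceq e^{k/2}/\sqrt n$. The real and imaginary parts of these $e_z$ are tame. Hence $|D(z)|\preceq e^{k/2}/\sqrt n$ on the disc, by Lemma~\ref{lem:lin}. By \eqref{eq:center} and Stirling's formula, $|D/p_m^2|\preceq(k!\,n)^{-1/2}$ on both circles $|z|=\sqrt k\pm1$.

Write $D=Fp_m^2+S_0$, with $F$ entire and $S_0$ a real polynomial of degree less than $k$. Cauchy's formula on the outer and on the inner circle, respectively, gives a number $\zeta\preceq(k!\,n)^{-1/2}$ such that
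\[
|F(z)|\le\zeta\ \text{ for }|z|\le\sqrt k,\qquad|S_0(z)/p_m(z)^2|\le\zeta\ \text{ for }|z|\ge\sqrt k.
\]
These bounds and $D\ge0$ show that the polynomial $S:=S_0+\zeta p_m^2$ is nonnegative on all of $\R$. By \eqref{eq:k},
\[
\int S\,dG\le\int D\,dG+2\zeta\tau_m\preceq\tau_m(k!\,n)^{-1/2}.
\]
Now $S$ is a sum of two squares of real polynomials of degree at most $m$. Expanding them in the basis $(p_i)$ and using the Cauchy--Schwarz inequality gives
\[
|S(z)|\le\Big(\int S\,dG\Big)\sum_{i\le m}|p_i(z)|^2/\tau_i.
\]
By interlacing, $p_i/p_{i+1}$ is the Cauchy transform of a probability measure on $[-A,A]$. Thus $|p_{i+1}(z)|\ge(B-A)|p_i(z)|$ for $|z|=B$. Also $\tau_{i+1}\le A^2\tau_i$. So the last term of the sum is the largest when $|z|=B$. With \eqref{eq:center} we obtain, on that circle,
\[
|D(z)|\le|S(z)|+2\zeta|p_m(z)|^2\preceq B^k(k!\,n)^{-1/2}.
\]
Cauchy's estimate now gives
\[
|\Lambda(H_j)|/\sqrt{j!}\preceq n^{-1/2}B^{k-j}\sqrt{j!/k!}.
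\]
The right side is log-convex in $j$, and its maximum over $0\le j\le k_-$ is attained at $k_-$. There it is at most $n^{-1/2}(2/B)^v$. The norm comparison in Lemma~\ref{lem:op}(ii) yields \eqref{eq:free}.

\medskip\noindent\textbf{Step 2: above degree $k_+$ only outlying atoms contribute.} Let $R:=C_0\sqrt k$, with $C_0$ chosen below. Split $\Gh=G_1+G_2+G_3$ into its restrictions to $\{|\theta|\le B\}$, $\{B<|\theta|\le R\}$ and $\{|\theta|>R\}$.

For $j\le2k$ the function $H_jM/\sqrt{j!}$ is tame and has norm $\preceq1$, by Lemma~\ref{lem:op}(ii)--(iii) for the weight $\phi$. So Lemma~\ref{lem:lin}(ii) gives
\begin{equation}\label{eq:mom}
\Big|\int\theta^jd(\Gh-G)\Big|\preceq\sqrt{j!/n},\qquad j\le2k.
\end{equation}
Put $\eta:=\sqrt{k!/n}$ and $d:=k+2$. For $j\le d$ the right side of \eqref{eq:mom} is $\preceq\eta B^{j-k}$, again by log-convexity.

Write $\omega(y):=y^dp_{m+1}(1/y)^2=\sum_lc_ly^l$ and $1/\omega(y)=\sum_lc_l'y^l$. By \eqref{eq:center} and Cauchy's estimate on $|y|=2/B$,
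\begin{equation}\label{eq:coef}
\sum_l(|c_l|+|c_l'|)B^{-l}\preceq1.
\end{equation}
Together with \eqref{eq:k} and \eqref{eq:mom}, this gives $\int p_{m+1}^2\,d(\Gh+G)\preceq\eta$.

Let $\mu_j:=\int\theta^jd(G_1-G)$. We claim that
\begin{equation}\label{eq:mu}
|\mu_j|\preceq\eta B^{j-k}\quad\text{uniformly in }j\ge0.
\end{equation}
For $j\le d$ this follows from \eqref{eq:mom}, because \eqref{eq:center} gives $|\theta|^j\preceq B^{j-k}p_{m+1}(\theta)^2$ for $|\theta|>B$. Consider next the coefficient of $y^j$ in $\omega(y)\sum_i\mu_iy^i$. For $j\le d$ its modulus is $\preceq\eta B^{j-k}$, by \eqref{eq:coef}. For $j>d$ it equals $\int\theta^{j-d}p_{m+1}^2\,d(G_1-G)$, which obeys the same bound. Multiplying by $1/\omega$ and using \eqref{eq:coef} proves \eqref{eq:mu}.

By \eqref{eq:mu} and \eqref{eq:herm},
\[
\sum_{j\ge k_+}\frac{|\mu_j|}{j!}\big(\|H_j\|+|\ell(H_j)|\big)\preceq n^{-1/2}\sum_{j\ge k_+}(C/B)^{j-k}.
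\]
Therefore the function $u_3:=\Pi_+^\perp e_{G_1-G}=\sum_{j\ge k_+}\mu_j\Pi_+^\perp H_j/j!$ has the property that
\begin{equation}\label{eq:u3}
\|u_3\|,\quad\ell(u_3)\quad\text{and}\quad\sqrt n\,\xi(u_3)\quad\text{are negligible}.
\end{equation}
For $\ell(u_3)$ we also used $|\ell(\Pi_+H_j)|\le\|\psi_{k_+}\|\|H_j\|$. For $\xi(u_3)$, replace $|\mu_j|$ by its nonrandom bound \eqref{eq:mu} and apply Markov's inequality.

We turn to $G_3$. Taking $j=2k$ in \eqref{eq:mom} and \eqref{eq:mu} gives
\begin{equation}\label{eq:out}
\int(\theta/\sqrt k)^{2k}d(G_2+G_3)\le e^{Ck}/\sqrt n.
\end{equation}
The observations, and hence the atoms of $\Gh$, lie in $[-k,k]$ with probability tending to one. For $\sqrt k\le|\theta|\le k$ and $i<k_+$, Lemma~\ref{lem:op}(iii) gives
\[
|\ip{q_i}{e_\theta}|=|\E(q_i/M)(\theta+Z)|\le e^{Ck}(|\theta|/\sqrt k)^{3k/2}.
\]
So $|\ip{q_i}{e_{G_3}}|$ and $G_3(\R)$ are at most $e^{Ck}C_0^{-k/2}/\sqrt n$, with $C$ independent of $C_0$. We fix $C_0$ so large that
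\begin{equation}\label{eq:far}
\|\Pi_+e_{G_3}\|\quad\text{and}\quad|\ell(e_{G_3})|\le\|\phi^{(r)}\|_\infty G_3(\R)\quad\text{are negligible}.
\end{equation}

Let $\Delta_1:=\Delta-e_{G_3}$. We have reached the decomposition
\begin{equation}\label{eq:dec}
\Delta_1=\Pi_-\Delta_1+u_1+u_2+u_3,\qquad u_1:=(\Pi_+-\Pi_-)\Delta_1,\quad u_2:=\Pi_+^\perp e_{G_2}\in\mathcal C_{k_+}.
\end{equation}

\medskip\noindent\textbf{Step 3: the size of $u_1$ and $u_2$.} We claim that
\begin{equation}\label{eq:size}
\|u_1\|+\|u_2\|=\Op(k^{1/4}/\sqrt n).
\end{equation}
Put $u:=u_1+u_2+u_3$. We first check that $\sqrt n\,u$ and $\sqrt n\,u_3$ are tame. By \eqref{eq:mom}, \eqref{eq:mu} and \eqref{eq:out}, the $j$th moment of $G_1+G_2-G$ is at most $e^{Ck}R^j/\sqrt n$ in absolute value, for every $j$. The same bound holds for $\mu_j$ when $j\ge k_+$. The generating function gives $|H_j(t)|/j!\le(2R)^{-j}e^{2R|t|+2R^2}$, and $H_j'=jH_{j-1}$. Hence $\sqrt n\,\Delta_1$ and $\sqrt n\sum_{j\ge k_+}\mu_jH_j/j!$ are tame. They differ from $\sqrt n\,u$ and $\sqrt n\,u_3$ by polynomials of degree less than $2k$ and norm at most $C\log n$. Indeed $\|\Pi_-\Delta_1\|\le Cn^{-1/2}\log n$, by Lemma~\ref{lem:lin}(ii) and \eqref{eq:far}.

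By \eqref{eq:kkt2}, $\Lambda(\Delta_1)=-\Lambda(M)\ge0$. By \eqref{eq:free}, $\Lambda(\Pi_-\Delta_1)=\op(1/n)$. Thus $\Lambda(u)\ge-\op(1/n)$, and Lemma~\ref{lem:lin}(iii) applied to $\sqrt n\,u$ gives
\[
\ip u\Delta\le\xi(u)+\op(1/n).
\]
By \eqref{eq:u3} and Lemma~\ref{lem:lin}(ii), $u_3$ contributes $\op(1/n)$ to each side. Moreover
\[
\ip{u_1+u_2}\Delta=\|u_1\|^2+\|u_2\|^2+\ip{u_2}{u_3}+\ip{u_1}{\Pi_+e_{G_3}}+\ip{u_2}{e_{G_3}},
\]
and the last term is nonnegative by Lemma~\ref{lem:cone}(i). Using \eqref{eq:u3} and \eqref{eq:far}, we get
\[
\|u_1\|^2+\|u_2\|^2\le\xi(u_1)+\xi(u_2)+\op(n^{-1/2})(\|u_1\|+\|u_2\|)+\op(1/n).
\]
The function $u_1$ lies in a nonrandom space of dimension $2v=o(\sqrt k)$, so $|\xi(u_1)|\le\|u_1\|\,\Op(\sqrt{v/n})$. By Lemma~\ref{lem:cone}(iii), $|\xi(u_2)|\le\|u_2\|\,\Op(k^{1/4}/\sqrt n)$. This proves \eqref{eq:size}.

\medskip\noindent\textbf{Step 4: conclusion.} Write $s_n=s_n(G,x)\asymp k^{r/2+1/4}/\sqrt n$ and $\psi:=\psi_{k_-}$. By \eqref{eq:psi}, $\|\psi\|\sim\sqrt n\,s_n$. By \eqref{eq:psi}, Lemma~\ref{lem:cone}(ii) and \eqref{eq:size},
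\[
|\ell(u_1)|+|\ell(u_2)|\le Ck^{r/2-1/4}\big(\sqrt v\,\|u_1\|+\|u_2\|\big)=\Op\big(s_n(\log k)^{-1/4}\big).
\]
So \eqref{eq:u3}, \eqref{eq:far} and \eqref{eq:dec} give $\ell(\Delta)=\ip\psi\Delta+\op(s_n)$. Lemma~\ref{lem:lin}(iii) and \eqref{eq:free} turn this into
\[
\fh^{(r)}(x)-f^{(r)}(x)=(\Pn-P)[\psi/M]+\op(s_n).
\]
The summands have second moment $\|\psi\|^2$ and mean $\ip\psi M$. Now $\ip{\psi_j}{H_i}=\ell(H_i)$ for $i<j$, and $|\ip{\psi_j}{H_i}|\le\|\psi_i\|\|H_i\|$ for $i\ge j$. The Hermite expansion of $M$ and \eqref{eq:psi}--\eqref{eq:herm} therefore give
\begin{equation}\label{eq:mean}
\sup_j|\ip{\psi_j}M|\le C\sum_iA^ie^{C\sqrt i}/\sqrt{i!}<\infty.
\end{equation}
Hence the variance of a summand is $(1+o(1))ns_n^2$. Since $\psi$ is tame, $P[(\psi/M)^4]\le e^{Ck}=o(n)$. Lyapunov's central limit theorem completes the proof.\qed

\subsection{Proof of Lemma~\ref{lem:op}}
Put $V:=-w'/w$, so that $|V(t)-t|\le A$.

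(i) Integration by parts gives $\int Vq_j^2w=0$ and $\int Vq_jq_{j-1}w=\ip{q_j'}{q_{j-1}}=j/a_j$. Hence $|b_j|\le A$ and $|a_j-j/a_j|\le A$.

(ii) By (i), $\|t^lp\|\le(C\sqrt{j+l})^l\|p\|$ for $p\in\mathcal P_j$. Sum the exponential series. The norm comparison follows because $M^{\pm1}\le Ce^{A|t|}$.

(iii) By (i), the zeros of $q_i$ have modulus at most $C\sqrt k$, and its leading coefficient is at most $C^{i+1}/\sqrt{i!}$. It remains to use $k^{i/2}/\sqrt{i!}\le e^{k/2}$.

(iv) The square root of the left side is
\[
N_{r,j}(w):=w(x)^{1/2}\sup\{|p^{(r)}(x)|:p\in\mathcal P_j,\ \|p\|\le1\}.
\]
For $w=\phi$ we use $H_i'=iH_{i-1}$ and the classical formula \citep[Section~8.22]{Sz75}
\[
H_i(x)\sqrt{\phi(x)/i!}=\pi^{-1/2}i^{-1/4}\{\cos(x\sqrt i-i\pi/2)+o(1)\},
\]
which holds uniformly on compact sets. Two consecutive squared cosines sum to $1+o(1)$, and the claim for $\phi$ follows.

Now let $w_1,w_2$ be two of our weights, so that $\log(w_1/w_2)$ is $2A$-Lipschitz. By (ii) with $s=\sqrt j$, there is a constant $C_1$ such that, for either weight, every element of $\mathcal P_{2j}$ has all but a fraction $O(e^{-j})$ of its squared norm on $I:=\{|t-x|\le C_1\sqrt j\}$. Fix $\varepsilon\in(0,1/4)$. There is a polynomial $g_0$ with $g_0(0)=1$ and
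\[
|g_0(y)|e^{-\varepsilon y^2/C_1^2}\le(1+\varepsilon)e^{-A|y|},\qquad y\in\R.
\]
To find it, recall that polynomial multiples of $e^{-\varepsilon y^2/(2C_1^2)}$ are uniformly dense in the continuous functions vanishing at infinity. Approximate a narrow bump of height one at the origin, and normalize. Put
\[
g(t):=g_0(t-x)\Big(1-\frac{(t-x)^2}{C_1^2j}\Big)^{\lceil\varepsilon j\rceil}.
\]
Then $g(x)=1$, each derivative of $g$ at $x$ is bounded in $j$, and $g^2w_2/w_2(x)\le(1+\varepsilon)^2w_1/w_1(x)$ on $I$. Multiply the extremal polynomial for $w_1$ by $g$ and use the product as a test polynomial for $w_2$. This gives
\[
N_{r,j}(w_1)\le(1+\varepsilon+o(1))\,N_{r,\lceil(1+3\varepsilon)j\rceil}(w_2)+C_\varepsilon\sum_{i<r}N_{i,j}(w_1).
\]
Apply this with $(w_1,w_2)=(w,\phi)$ and $(\phi,w)$, use induction on $r$, and let $j\to\infty$ and then $\varepsilon\to0$.

(v) Let $K_r:=\sum_{i<j}q_i^{(r)}(x)q_i$, which represents $p\mapsto p^{(r)}(x)$ on $\mathcal P_j$. Integration by parts gives
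\[
\int(t-x)VK_r^2w=\|K_r\|^2+2\ip{(t-x)K_r'}{K_r}=(1+2r)\|K_r\|^2.
\]
Since $(t-x)V\ge(t-x)^2-2A|t-x|$, we get $\|(t-x)K_r\|\le C\|K_r\|$. Differentiating the Christoffel--Darboux formula $r$ times in $x$ gives
\[
(t-x)K_r-rK_{r-1}=a_j\{q_{j-1}^{(r)}(x)q_j-q_j^{(r)}(x)q_{j-1}\}.
\]
Taking norms and using (iv) yields $a_j|q_j^{(r)}(x)|\le Cj^{r/2+1/4}$. Now use (i).\qed

\subsection{Proof of Lemma~\ref{lem:cone}}
Let $(t_0,\dots,t_j)$ have density proportional to $\prod_{a<b}(t_a-t_b)^2\prod_aw(t_a)$. Each $t_a$ has marginal density $(j+1)^{-1}\sum_{i\le j}q_i^2w$. Write $\ip{\Pi_j^\perp g}{\Pi_j^\perp h}$ as a ratio of Gram determinants and apply Andr\'eief's identity. This gives
\[
\ip{\Pi_j^\perp g}{\Pi_j^\perp h}\propto\E\{g[t_0,\dots,t_j]\,h[t_0,\dots,t_j]\},
\]
where brackets denote divided differences and $\propto$ hides a positive constant depending only on $j$ and $w$. Let $Y$ and $Y'$ be convex combinations of $t_0,\dots,t_j$ whose weight vectors are independent and uniform on the simplex. By the Hermite--Genocchi formula for divided differences,
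\begin{align}
\ip{\Pi_j^\perp e^{\theta t}}{\Pi_j^\perp e^{\theta't}}&\propto(\theta\theta')^j\,\E e^{\theta Y+\theta'Y'},\label{eq:gram}\\
Q_j(\theta):=\ip{q_j}{e^{\theta t}}&\propto\theta^j\,\E e^{\theta Y}.\label{eq:Q}
\end{align}
These formulas hold for every $j$. For even $j$, \eqref{eq:gram} proves (i).

(ii) Put $\rho:=C_0\sqrt j$ and let $0<\theta\le\rho$. The Christoffel--Darboux formula and the identity $(e^{\theta x}-e^{\theta t})/(x-t)=\int_0^\theta e^{(\theta-s)x+st}ds$ give
\begin{equation}\label{eq:cd}
(\Pi_j^\perp e^{\theta t})(x)=a_j\int_0^\theta e^{(\theta-s)x}\{q_j(x)Q_{j-1}(s)-q_{j-1}(x)Q_j(s)\}\,ds.
\end{equation}
By \eqref{eq:Q}, every $Q_i$ is positive on $(0,\infty)$. Since $\E Y$ is the average of $b_0,\dots,b_j$, convexity of $\log\E e^{sY}$ gives $(\log Q_j)'(s)\ge j/s-A\ge\sqrt j/C$ for $0<s\le\rho$. Hence
\[
I_j:=\int_0^\theta e^{(\theta-s)x}Q_j(s)\,ds\le CQ_j(\theta)/\sqrt j.
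\]
The recurrence gives $Q_j'=a_{j+1}Q_{j+1}+b_jQ_j+a_jQ_{j-1}$, so $a_jQ_{j-1}\le Q_j'+AQ_j$. Integrating by parts,
\[
a_j\int_0^\theta e^{(\theta-s)x}Q_{j-1}(s)\,ds\le Q_j(\theta)+2AI_j\le CQ_j(\theta).
\]
Differentiate \eqref{eq:cd} up to $r$ times in $x$. Derivatives of the exponential cost a factor at most $\rho$ each, and those of $q_j$ and $q_{j-1}$ are bounded by Lemma~\ref{lem:op}(v). We obtain
\[
|\ell(\Pi_j^\perp e^{\theta t})|\le Cj^{r/2-1/4}Q_j(\theta).
\]
Since $j$ is even, reflection gives the same bound for $-\rho\le\theta\le0$. Integrating against $e^{-\theta^2/2}d\nu(\theta)$ gives $|\ell(u)|\le Cj^{r/2-1/4}\ip{q_j}u$, which proves (ii).

(iii) Let $\gamma_\theta$ be the unit vector in the direction of $\theta^{-j}\Pi_j^\perp e^{\theta t}$. It is a smooth function of $\theta$, including at $\theta=0$. Let $\Gamma(\theta):=\log\E e^{\theta(Y+Y')}$. By \eqref{eq:gram}, with moments computed under the law tilted by $e^{\theta(Y+Y')}$,
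\[
\|\partial_\theta\gamma_\theta\|^2=\mathrm{Cov}_\theta(Y,Y')\le\tfrac14\mathrm{Var}_\theta(Y+Y')=\tfrac14\Gamma''(\theta).
\]
Since $e^{\theta(Y+Y')}\le\sum_ae^{2|\theta t_a|}$, Lemma~\ref{lem:op}(ii) gives $\Gamma\le Cj$ on $[-2\rho,2\rho]$. As $\Gamma$ is convex and vanishes at zero, it follows that $|\Gamma|\le Cj$ there, and that $\Gamma'(\rho)-\Gamma'(-\rho)\le Cj/\rho$. By the Cauchy--Schwarz inequality, the curve $(\gamma_\theta)_{|\theta|\le\rho}$ has length at most $C\sqrt j$.

Partition $[-\rho,\rho]$ into $O(\sqrt j)$ intervals $U$, on each of which the curve has length at most one. Every $u\in\mathcal C_j$ has the form $\int\gamma_\theta\,d\tilde\nu(\theta)$ with $\tilde\nu\ge0$. All inner products $\ip{\gamma_\theta}{\gamma_{\theta'}}$ are nonnegative, and they are at least $1/2$ within one interval. Therefore $\|u\|^2\ge\frac12\sum_U\tilde\nu(U)^2$, and
\[
\xi(u)^2\le2\|u\|^2\sum_U\sup_{\theta\in U}\xi(\gamma_\theta)^2.
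\]
For any $\theta_0\in U$ we have $\sup_U|\xi(\gamma_\theta)|\le|\xi(\gamma_{\theta_0})|+\int_U|\xi(\partial_\theta\gamma_\theta)|\,d\theta$. By Minkowski's inequality, this has second moment at most $4/n$.\qed

\subsection{Proof of Lemma~\ref{lem:lin}}
Let $T:=2\sqrt{\log n}$. We work on events of probability tending to one, on which the data and the support of $\Gh$ lie in $[-T,T]$. Write $d_H^2(g,f):=\int(\sqrt g-\sqrt f)^2$.

\emph{A Hellinger bound.} We recall the entropy argument of \citet{GV01} and \citet{Z09}. For a prior $\nu$ on $[-T,T]$, the coefficient of $H_j\phi/\sqrt{j!}$ in $f_\nu$ is at most $T^j/\sqrt{j!}\le n^2$ in modulus. These basis functions have $L^1$ and $L^\infty$ norms at most $\sqrt{j+1}$. Truncating at $j=C\log n$ and discretizing the coefficients shows that such mixtures have an $n^{-4}$-net, for both norms, consisting of at most $e^{C(\log n)^2}$ densities. Each density $g$ satisfies $\E\prod_i(g/f)^{1/2}(X_i)\le e^{-nd_H^2(g,f)/2}$. By Markov's inequality and a union bound,
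\[
\Pn[\log(g/f)]+d_H^2(g,f)\le C(\log n)^2/n
\]
for all $g$ in the net. Taking $\theta=X_i$ in \eqref{eq:kkt} gives $\fh(X_i)\ge\phi(0)/n$, so the bound extends to $g=\fh$. Both terms are then nonnegative, and each is at most $C(\log n)^2/n$. Part (i) follows from \eqref{eq:kkt2} and
\[
-\Lambda(M)=\Pn[1-f/\fh]\le\Pn[\log(\fh/f)].
\]

\emph{The tails.} Let $T_1:=(\frac43\log n)^{1/2}$ and $J:=[-T_1,T_1]$. For tame $u$, put $h:=u/M$ and $\chi:=h(f/\fh-1)$. Then
\[
\ip u\Delta=(\Ph-P)[h],\qquad\Lambda(u)-\xi(u)+\ip u\Delta=(\Pn-\Ph)[\chi].
\]
We have $|h|+|h'|\le\Psi$, where $\Psi(t):=\exp\{(L+1)(k+\sqrt k|t|)\}$. Because $k=o(\log n)$, $\Psi=n^{o(1)}$ on $[-3T,3T]$. We claim that
\[
P[\Psi;J^c]+\Pn[\Psi;J^c]+\Ph[\Psi;J^c]+\Pn[\Psi f/\fh;J^c]\le n^{-2/3+o(1)}.
\]
The first term is a Gaussian tail integral, and the second follows from Markov's inequality. For the third, use $\fh\le2f+2(\fh^{1/2}-f^{1/2})^2$ on $[-3T,3T]$ and $\fh(t)\le\phi(|t|-T)$ outside. For the fourth, use $f(t)\le e^{-(T_1-A)^2/2}\phi(|t|-T_1)$ on $J^c$, and then \eqref{eq:kkt} at $\theta=\pm T_1$. Thus $J^c$ contributes at most $n^{-2/3+o(1)}$ in (ii) and (iii), uniformly in $u$.

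\emph{The central interval.} On $[-T,T]$, both $\log f$ and $\log\fh$ are $2T$-Lipschitz. Suppose that $\fh/f\notin[1/4,4]$ at a point of $J$. Then $\fh/f\notin[1/2,2]$ on an interval of length of order $1/T$ on which $f\ge n^{-2/3-o(1)}$. This contradicts the Hellinger bound. So $1/4\le\fh/f\le4$ on $J$, and
\[
\int_J(\fh-f)^2/f\le9\,d_H^2(\fh,f)\le C(\log n)^2/n.
\]
The Cauchy--Schwarz inequality proves (ii). It also follows that $P[\chi^2;J]$ and $|(\Ph-P)[\chi;J]|$ are at most $n^{-1+o(1)}$.

It remains to bound $(\Pn-P)[\chi;J]$. Divide $J$ into $\lceil n^{2/3}\rceil$ equal cells $I$. On $J$ the function $\chi$ is $n^{o(1)}$-Lipschitz, so it is within $n^{-2/3+o(1)}$ of a function $\bar\chi$ that is constant on cells. Then
\[
|(\Pn-P)[\bar\chi;J]|^2\le P[\bar\chi^2;J]\sum_I\frac{\{\Pn(I)-P(I)\}^2}{P(I)}.
\]
The sum does not depend on $u$ and has expectation $O(n^{-1/3})$. Hence $|(\Pn-P)[\chi;J]|\le n^{-2/3+o(1)}$ for all tame $u$, which proves (iii).\qed

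\subsection{Proof of Theorem~\ref{thm:eff}}\label{sec:pfeff}
Enlarge $A$ so that $|x|\le A$. Since $\mathcal N_\varepsilon(G)\subset\mathcal G(A,(1-\varepsilon)c)$, the statement about the NPMLE follows from Theorem~\ref{thm:main}.

For the lower bound we keep the notation of Section~\ref{sec:pfmain} and construct a least favorable submodel. Let $j:=k-\lceil k/\sqrt{\log k}\,\rceil$, so that $j\sim k$ and
\begin{equation}\label{eq:gap}
e^{Kk}\sqrt{j!/k!}\to0\quad\text{for every constant }K.
\end{equation}
Put $u:=(\psi_j-\ip{\psi_j}M)/\|\psi_j\|$. Then $\int u\phi=0$. By \eqref{eq:psi} and \eqref{eq:mean}, $\|u\|\to1$ and $\ell(u)\sim\sqrt n\,s_n$. Write $u=\sum_i\beta_iH_i/i!$. We have $\beta_i=0$ for $i=0$ and for $i\ge j$, and $|\beta_i|\preceq\sqrt{j!}$ by Lemma~\ref{lem:op}(ii).

Let $\beta$ be the linear functional on polynomials with $\beta(\theta^i)=\beta_i$, and define
\[
g:=\sum_{i<k}\beta(p_i)\,p_i/\tau_i,\qquad d\nu:=g\,dG.
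\]
Then $\int\theta^id\nu=\beta_i$ for $i<k$. The zeros of $p_i$ lie in $[-A,A]$ and $\tau_i\ge c^i$, so
\[
\sup_{[-A,A]}|g|\le e^{Ck}\sqrt{j!}=o(\sqrt n),
\]
by \eqref{eq:gap} and $k!=ne^{O(k)}$. Moreover $e_\nu-u=\sum_{i\ge k}(\int\theta^id\nu)H_i/i!$. Hence \eqref{eq:herm} and \eqref{eq:gap} give
\begin{equation}\label{eq:approx}
\|e_\nu-u\|+|\ell(e_\nu-u)|\le e^{Ck}\sqrt{j!}\sum_{i\ge k}C^i/\sqrt{i!}\to0.
\end{equation}

For fixed $t\in\R$ and large $n$, the measure $G_{n,t}:=G+t\nu/\sqrt n$ belongs to $\mathcal N_\varepsilon(G)$. Its mixture density is $f\cdot(1+th_n/\sqrt n)$, where $h_n:=e_\nu/M$. We have $P[h_n]=0$, $P[h_n^2]\to1$ and $\|h_n\|_\infty=o(\sqrt n)$. By Taylor expansion and the Lindeberg theorem, the log-likelihood ratio of $G_{n,t}$ to $G$ is $tZ_n-t^2/2+\op(1)$ under $G$, with $Z_n\stackrel{d}{\to}N(0,1)$. Also
\[
\frac{f_{G_{n,t}}^{(r)}(x)-f^{(r)}(x)}{s_n}\to t,\qquad\frac{s_n(G_{n,t},x)}{s_n}\to1.
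\]
Under these conditions, the H\'ajek--Le Cam minimax theorem \citep[Theorem~3.11.5]{VW96} states that
\[
\sup_I\,\liminf_{n\to\infty}\,\max_{t\in I}\E_{G_{n,t}}W\big(\{T_n-f_{G_{n,t}}^{(r)}(x)\}/s_n\big)\ge\E W(Z),
\]
where $I$ ranges over the finite subsets of $\R$. Since $\sup_y|W(by)-W(y)|\to0$ as $b\to1$, we may replace $s_n$ by $s_n(G_{n,t},x)$.\qed

\subsection{Proof of Corollary~\ref{cor:post}}
We have $\phi^{(i)}(x-\theta)=H_i(\theta-x)\phi(x-\theta)$. Expanding $h(\theta)$ in the polynomials $H_i(\theta-x)$ gives
\[
\delta_h(G,x)=\frac{f_G^{(r)}(x)+\sum_{i<r}\alpha_i(x)f_G^{(i)}(x)}{f_G(x)},
\]
with polynomials $\alpha_i$ that do not depend on $G$. On our class $f_G(x)$ is bounded away from zero, and each $f_G^{(i)}(x)$ is bounded. For $i<r$, Theorem~\ref{thm:main} shows that $\fh^{(i)}(x)-f^{(i)}(x)=\op(s_n)$ uniformly. Therefore
\[
\delta_h(\Gh,x)-\delta_h(G,x)=\frac{\fh^{(r)}(x)-f^{(r)}(x)}{f(x)}+\op(s_n),
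\]
which gives the limit law. Along the submodel of Section~\ref{sec:pfeff} we also have $f_{G_{n,t}}^{(i)}(x)-f^{(i)}(x)=O(k^{i/2+1/4}/\sqrt n)=o(s_n)$ for $i<r$. This follows from Lemma~\ref{lem:op}(iv) applied to $u$, and from \eqref{eq:approx}, which holds for derivatives of any fixed order. Hence $\delta_h(G_{n,t},x)-\delta_h(G,x)=(t+o(1))s_n/f(x)$, and the lower bound follows as before.\qed

\end{document}
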